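\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Av}{Av}

\title{Improved Lower Bounds for Individual Dirichlet Eigenvalues\\
via Hyperplane Sweeping and Two-Point Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Dirichlet eigenvalues of every open set
$\Omega\subset\R^n$ of finite measure satisfy
\[
\lambda_k\geq0.95\,\frac{4\pi k}{|\Omega|}\quad(n=2),
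\qquad
\lambda_k\geq0.93\,(2\pi)^2\Bigl(\frac{k}{\omega_n|\Omega|}\Bigr)^{2/n}\quad(n\geq3)
\]
for all $k\geq1$. P\'olya's conjecture predicts the coefficient one. The
coefficients recently obtained by Wang and Xie are about $0.681$ for $n=2$ and
$0.748$ for $n=3$, and we improve their coefficient in every dimension.
Sweeping $\Omega$ by hyperplanes reduces the problem to an inequality for a
Fourier multiplier on arbitrary open subsets of $\R^{n-1}$. We establish that
inequality by means of a two-point estimate for functions with disjoint
supports. No hypothesis is placed on the boundary or the topology of $\Omega$.
P\'olya's conjecture itself is not proved, and we show that the present
reduction cannot give the coefficient one.
\end{abstract}

\section{Introduction}

Consider an open set $\Omega\subset\R^n$, $n\geq2$, with
$0<V=|\Omega|<\infty$, and list its Dirichlet eigenvalues with multiplicity as
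$0<\lambda_1\leq\lambda_2\leq\cdots$. Write $\omega_n$ for the volume of the
unit ball and $C_n=(2\pi)^2\omega_n^{-2/n}$. We are concerned with the largest
$c$ for which
\begin{equation}\label{eq:individual}
\lambda_k\geq c\,C_nV^{-2/n}k^{2/n}
\qquad\text{for all }\Omega\text{ and all }k\geq1.
\end{equation}
By Weyl's law $c\leq1$. P\'olya conjectured that $c=1$ and proved the
corresponding inequality for tiling domains \cite{Polya}.

The Berezin--Li--Yau inequality \cite{Berezin,LiYau} yields $c=n/(n+2)$. Wang
and Xie raised this value, first by an energy envelope \cite{WX1} and then by
coupled Fourier projections \cite{WX2}. We denote the coefficient of
\cite[Theorem~4.1]{WX2} by $C_n^{\mathrm{WX}}$.

In this paper we prove \eqref{eq:individual} with a coefficient
$C_n^{\mathrm{sw}}$ that satisfies
\begin{equation}\label{eq:main}
C_2^{\mathrm{sw}}>0.95,\qquad C_n^{\mathrm{sw}}>0.93\quad(n\geq3),
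\end{equation}
and, in every dimension,
\begin{equation}\label{eq:chain}
\max\Bigl\{C_n^{\mathrm{WX}},\Bigl(\frac{\pi}{2e}\Bigr)^{1/n}\Bigr\}
<b_n<C_n^{\mathrm{sw}}<1.
\end{equation}
The auxiliary number $b_n$ is given explicitly in \eqref{eq:bn}.

The proof has two parts. The first is a counting argument. It shows that
\eqref{eq:individual} holds with $c=(\omega_n/(2\int\sigma))^{2/n}$ whenever the
Fourier multiplier $S_\sigma$ on $\R^{n-1}$, with symbol $\sigma\geq0$, satisfies
\begin{equation}\label{eq:admissible}
\int_O|S_\sigma v|^2\dd y\geq\int_O\bigl(|v|^2-|\nabla v|^2\bigr)\dd y
\qquad\text{for all open }O\subset\R^{n-1}\text{ and }v\in C_c^\infty(O).
\end{equation}
The second part constructs symbols with small integral. The difficulty in
\eqref{eq:admissible} is the part $g$ of $S_\sigma v$ that lies outside $O$. The
orthogonality of $g$ and $v$ leads only to $b_n$. To pass this value we use that
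$g$ and $v$ have disjoint supports, and compare their values at pairs of points.
This gives quadratic inequalities for $(\wh v,\wh g)$ that hold for every open
set $O$, and these are responsible for \eqref{eq:main}.

We now relate this to the closest earlier work. Table~\ref{tab:constants}
compares the universal coefficients. In the plane, Speciel \cite{Speciel}
obtained $c=2/3$ from a trace identity. The coefficient one is known for certain
products \cite{Laptev}, for balls \cite{FLPS} and, by a theorem of Tang and Wang
\cite{TW}, for bounded simply connected planar domains. Our planar bound is thus
of interest for domains with holes, whose number and shape are unrestricted.

The idea of counting eigenvalues by a unitary evolution whose generator is
positive, with trace proportional to the volume, is taken from \cite{TW}. It is
also related to matrix Pr\"ufer phases; see \cite{SBU}. Our evolution runs across
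parallel hyperplanes instead of along boundary curves. Lemma~\ref{lem:volterra}
belongs to the classical theory of dissipative Volterra operators \cite{GK}.
Lemma~\ref{lem:two-point} is similar in spirit to the inequality of Clauser,
Horne, Shimony and Holt \cite{CHSH}, since it exploits that the translates of an
indicator function commute.

\begin{table}[ht]
\centering
\caption{Coefficients in \eqref{eq:individual}, truncated to three decimals. The
third column reproduces the numerical values in \cite{WX2}. The last column is
proved below.}\label{tab:constants}
\begin{tabular}{ccccc}
\toprule
$n$ & Li--Yau & Wang--Xie & $b_n$ & lower bound for $C_n^{\mathrm{sw}}$\\
\midrule
2 & 0.500 & 0.681 & 0.906 & 0.950\\
3 & 0.600 & 0.748 & 0.908 & 0.931\\
4 & 0.666 & 0.792 & 0.918 & 0.930\\
5 & 0.714 & 0.823 & 0.927 & 0.933\\
\bottomrule
\end{tabular}
\end{table}

Section~\ref{sec:prelim} fixes notation and proves the operator lemma.
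Section~\ref{sec:tools} contains the sweeping estimate and the two-point
inequality. Section~\ref{sec:symbols} constructs the symbols.
Section~\ref{sec:constant} defines $C_n^{\mathrm{sw}}$ and proves
\eqref{eq:main} and \eqref{eq:chain}.

\section{Preliminaries}\label{sec:prelim}

Put $d=n-1$ and write $x=(t,y)\in\R\times\R^d$. The sections of $\Omega$ are
$\Omega_t=\{y:(t,y)\in\Omega\}$. The unitary Fourier transform in $y$ is denoted
by $v\mapsto\wh v(\eta)$, and we abbreviate $X=|\eta|^2$.

A \emph{symbol} is a bounded, even, compactly supported measurable function
$\sigma:\R^d\to[0,\infty)$. It defines the operator
$\wh{S_\sigma v}=\sigma\wh v$, which preserves real functions. On functions of
$(t,y)$, this operator acts in $y$. We call $\sigma$ \emph{admissible} if
\eqref{eq:admissible} holds, and we set
\[
K(\sigma)=\frac{2}{\omega_n}\int_{\R^d}\sigma\dd\eta .
\]
The hemisphere $\sigma_*=(1-X)_+^{1/2}$ has $K(\sigma_*)=1$. For a bounded
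operator we write $\Imm T=(T-T^*)/2\ii$.

\begin{lemma}[Counting by a dissipative Volterra operator]\label{lem:volterra}
Let $T$ be a compact operator on a separable complex Hilbert space, with
spectrum $\{0\}$, such that $\Imm T$ is nonnegative and trace class. Suppose that
$\langle Tf,f\rangle$ is real and greater than $\|f\|^2$ for all nonzero $f$ in a
subspace $L$ of dimension $k$. Then $\pi k\leq\Tr\Imm T$.
\end{lemma}

\begin{proof}
A matrix $M$ with $\Imm M>0$ has its eigenvalues in the open upper half-plane.
Let $\vartheta(M)$ be the sum of their arguments, taken in $(0,\pi)$. In an
orthogonal block decomposition, both $M_{11}$ and the Schur complement
$M'=((M^{-1})_{22})^{-1}$ have positive imaginary part, and
$\det M=\det M_{11}\det M'$. Hence
$\vartheta(M)-\vartheta(M_{11})-\vartheta(M')$ is a continuous
$2\pi\mathbb Z$-valued function on the convex set $\{\Imm M>0\}$. It vanishes at
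$M=\ii I$, and so everywhere. In particular,
\begin{equation}\label{eq:arg}
\vartheta(M_{11})\leq\vartheta(M).
\end{equation}

Choose finite-rank orthogonal projections $\Pi_N\uparrow I$ whose ranges contain
$L$. Let $T_N$ be the compression of $T$ to the range of $\Pi_N$. Since
$\Pi_NT\Pi_N\to T$ in norm, the spectral radius $r_N$ of $T_N$ tends to zero. The
eigenvalues $\tau_j$ of $T_N$ have nonnegative imaginary parts.

Apply \eqref{eq:arg} to $M=I-T_N^*+\ii\delta I$, with $L$ as the first block.
That block is the sum of a negative definite Hermitian matrix and $\ii\delta I$.
Letting $\delta\downarrow0$, we obtain for large $N$
\[
\pi k\leq\sum_j\arg(1-\bar\tau_j)
\leq\sum_j\frac{\Imm\tau_j}{1-r_N}\leq\frac{\Tr\Imm T}{1-r_N}.
\]
Now let $N\to\infty$.
\end{proof}

\section{Hyperplane Sweeping and Two-Point Inequalities}\label{sec:tools}

\subsection{The sweeping estimate}

\begin{proposition}[Sweeping estimate]\label{prop:sweep}
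If $\sigma$ is admissible, then \eqref{eq:individual} holds with
$c=K(\sigma)^{-2/n}$.
\end{proposition}

\begin{proof}
Put $s_0=(2\pi)^{-d}\int\sigma$. By scaling, it suffices to show that
$\lambda_k<1$ implies $\pi k\leq s_0V$.

If $\lambda_k<1$, there is a $k$-dimensional complex space
$E\subset C_c^\infty(\Omega)$ such that $\|\nabla u\|<\|u\|$ for $0\neq u\in E$.
We replace $\Omega$ by a finite union of bounded open coordinate boxes that is
contained in $\Omega$ and contains the supports of these functions. This does
not increase $V$. Let $P$ and $P_t$ denote multiplication by $\one_\Omega$ and
$\one_{\Omega_t}$. Applying \eqref{eq:admissible} on each section gives
\begin{equation}\label{eq:negative}
\|\partial_tu\|^2<\|u\|^2-\|\nabla_yu\|^2\leq\|PS_\sigma u\|^2
\qquad(0\neq u\in E).
\end{equation}

Let $\Psi=S_{\sqrt\sigma}$. The bounded self-adjoint operator $\Psi P_t\Psi$ is
piecewise constant in $t$. Hence the equation
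\[
U'(t)=-\ii\,\Psi P_t\Psi\,U(t),\qquad U(0)=I,
\]
defines unitary operators on $L^2(\R^d)$. Put $A(t)=U(t)^*\Psi P_t$, so that
$\|A(t)\|_{\mathrm{HS}}^2=s_0|\Omega_t|$. On $L^2(\Omega)$ define
\[
(Tf)(t)=2\ii\,A(t)^*\int_{-\infty}^tA(s)f(s)\dd s,
\qquad
Bf=\int_\R A(s)f(s)\dd s .
\]
The operator $T$ is Hilbert--Schmidt. If the projection of $\Omega$ on the
$t$-axis lies in an interval of length $\ell$, then
$\|T^j\|\leq(2\|\sigma\|_\infty\ell)^j/(j-1)!$. Thus $T$ has spectrum $\{0\}$.
Moreover,
\[
\Imm T=B^*B\geq0,\qquad
\Tr\Imm T=\int_\R\|A(t)\|_{\mathrm{HS}}^2\dd t=s_0V.
\]

For $u\in E$ put $f=-\ii\partial_tu+PS_\sigma u\in L^2(\Omega)$. Then
\[
(U^*\Psi u)'=U^*\Psi(\ii P_tS_\sigma u+\partial_tu)=\ii Af,
\]
and therefore $Tf=2PS_\sigma u$. The number
$\langle-\ii\partial_tu,PS_\sigma u\rangle=\langle-\ii\partial_tu,S_\sigma u\rangle$
is real by Plancherel's theorem. Consequently
\[
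\langle f-Tf,f\rangle
=\langle-\ii\partial_tu-PS_\sigma u,\,-\ii\partial_tu+PS_\sigma u\rangle
=\|\partial_tu\|^2-\|PS_\sigma u\|^2 .
\]
By \eqref{eq:negative}, this is negative for $u\neq0$. Hence $u\mapsto f$ is
injective, and Lemma~\ref{lem:volterra} applies to its range.
\end{proof}

\subsection{The two-point inequality}

Let $e\in\mathbb S^{d-1}$ and $h,a,\alpha\in\R$. Put $\zeta=e\cdot\eta$ and
\[
\rho=a\zeta\sin(h\zeta)-\alpha\cos(h\zeta).
\]
Given a finite nonnegative measure $\nu$ with compact support in the parameters
$(e,h,a,\alpha)$, define
\begin{equation}\label{eq:pmq}
p(\eta)=\int\rho^2\dd\nu,\qquad
m(\eta)=\int\rho\cos(h\zeta)\dd\nu,\qquad
q(\eta)=\int\sin^2(h\zeta)\dd\nu .
\end{equation}

\begin{lemma}[Two-point inequality]\label{lem:two-point}
Let $O\subset\R^d$ be open. Let $v\in C_c^\infty(O)$ and $g\in L^2(\R^d)$ be
real, with $g=0$ on $O$. Then
\begin{equation}\label{eq:two-point}
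\int_{\R^d}\Bigl(p\,|\wh v|^2+2m\Ree\bigl(\wh v\,\overline{\wh g}\bigr)
+q\,|\wh g|^2\Bigr)\dd\eta\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix the parameters, put $y_\pm=y\pm he$, and set
\[
R(y)=-\frac a2\bigl(\partial_ev(y_+)-\partial_ev(y_-)\bigr)
-\frac\alpha2\bigl(v(y_+)+v(y_-)\bigr).
\]
Then $\wh R=\rho\wh v$. We claim that
\[
g(y_+)g(y_-)\leq\Bigl(\frac{g(y_+)+g(y_-)}2+R(y)\Bigr)^2 .
\]
If one of the points $y_\pm$ lies in $O$, the left side is zero. If neither does,
then $R(y)=0$, and the claim follows from $(g(y_+)-g(y_-))^2\geq0$.

Integrating in $y$ and using Plancherel's theorem, we get
\[
\int\cos(2h\zeta)|\wh g|^2\dd\eta
\leq\int\bigl|\cos(h\zeta)\wh g+\rho\wh v\bigr|^2\dd\eta .
\]
Expand the square, use $\cos^2(h\zeta)-\cos(2h\zeta)=\sin^2(h\zeta)$, and
integrate against $\nu$.
\end{proof}

\subsection{A pointwise criterion for admissibility}

For $\beta\in\R$ and $p,m,q$ as in \eqref{eq:pmq}, set
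\[
G=1-q,\qquad D=X-1-p,\qquad l=\beta-m,
\]
and, for $\tau\in\R$,
\begin{equation}\label{eq:Phi}
\Phi(\eta,\tau)=G(\tau^2+D)-(\tau-l)^2=GD-l^2+2l\tau-q\tau^2 .
\end{equation}
The second expression shows that
\begin{equation}\label{eq:truncate}
\Phi(\eta,\tau_+)\geq\Phi(\eta,\tau)\qquad\text{whenever }l(\eta)\geq0 .
\end{equation}

\begin{proposition}[Pointwise criterion]\label{prop:criterion}
Let $\sigma$ be a symbol. If $G(\eta)>0$ and $\Phi(\eta,\sigma(\eta))\geq0$ for
all $\eta$, then $\sigma$ is admissible.
\end{proposition}

\begin{proof}
It suffices to treat real $v$. Put $g=(1-\one_O)S_\sigma v$. The left side of
\eqref{eq:admissible} minus the right side equals
\[
\int\bigl(|\sigma\wh v-\wh g|^2+(X-1)|\wh v|^2\bigr)\dd\eta .
\]
Add $2\beta\int vg\dd y=0$ and subtract the left side of \eqref{eq:two-point}.
This gives the lower bound
\[
\int\Bigl((\sigma^2+D)|\wh v|^2-2(\sigma-l)\Ree\bigl(\wh v\,\overline{\wh g}\bigr)
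+G|\wh g|^2\Bigr)\dd\eta .
\]
The integrand is a Hermitian form with diagonal entry $G>0$ and determinant
$\Phi\geq0$. It is therefore nonnegative.
\end{proof}

For $\nu=0$ and $\beta>0$, the criterion reads $2\beta\sigma\geq1+\beta^2-X$. The
smallest integral is then attained by $\sigma=(\tau_0)_+$, where
\begin{equation}\label{eq:parabola}
\tau_0=\frac{1+\beta^2-X}{2\beta},\qquad\beta=n^{-1/2}.
\end{equation}
The resulting coefficient is
\begin{equation}\label{eq:bn}
b_n=K((\tau_0)_+)^{-2/n}
=\left(\frac{2\omega_{n-1}}{\sqrt n\,\omega_n}
\Bigl(1+\frac1n\Bigr)^{(n-1)/2}\right)^{-2/n}.
\end{equation}

\section{Explicit Admissible Symbols}\label{sec:symbols}

In this section $2\leq n\leq5$. Let $\Av$ denote the average over
$e\in\mathbb S^{d-1}$, and put $\phi(s)=1-s/2$. We choose the parameters
\[
h=\frac{2s}3,\qquad a=\frac65\,\phi(s),\qquad\alpha=\frac{ah}{n},
\qquad0\leq s\leq1,
\]
and the measure
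\[
\int(\,\cdot\,)\dd\nu=\mu\,\Av\int_0^1(\,\cdot\,)\dd s,
\qquad \mu=\frac85\ \ (n=2),\qquad\mu=2\ \ (n=3,4,5).
\]
For $n=2,3,4,5$ we take $\beta=\frac23,\ 0.54,\ 0.49,\ 0.45$, respectively. The
functions $G,D,l$ are then radial. We write $\theta=\frac43|\eta|$.

On the interval $0\leq X\leq1.44$, that is, $0\leq\theta\leq1.6$, we use the
variable $z=X/0.72-1\in[-1,1]$ and the Chebyshev polynomials $T_j(z)$. Let $\tau$
be the polynomial in Table~\ref{tab:cheb}, and define
\begin{equation}\label{eq:sigma}
\sigma_n=\tau_+\quad\text{for }X\leq1.44,\qquad\sigma_n=0\quad\text{for }X>1.44 .
\end{equation}

\begin{table}[ht]
\centering
\caption{Chebyshev coefficients, in units of $10^{-5}$. These integers define the
four polynomials exactly.}\label{tab:cheb}
\begin{tabular}{ccrrrrrr}
\toprule
$n$ & & $T_0$ & $T_1$ & $T_2$ & $T_3$ & $T_4$ & $T_5$\\
\midrule
2 & $\tau$ & $47965$ & $-60173$ & $-5535$ & $82$ & $338$ & $70$\\
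 & $\tilde G$ & $84491$ & $-15003$ & $498$ & $-8$ & &\\
 & $\tilde D$ & $-32279$ & $67550$ & $-3485$ & $98$ & &\\
 & $\tilde l$ & $58640$ & $-27932$ & $1399$ & $-29$ & &\\
\midrule
3 & $\tau$ & $48060$ & $-64730$ & $-5780$ & $310$ & $270$ & $30$\\
 & $\tilde G$ & $90070$ & $-9690$ & $237$ & $-3$ & &\\
 & $\tilde D$ & $-30746$ & $69513$ & $-1599$ & $37$ & &\\
 & $\tilde l$ & $53352$ & $-17761$ & $654$ & $-11$ & &\\
\midrule
4 & $\tau$ & $48580$ & $-69100$ & $-5140$ & $430$ & $180$ &\\
 & $\tilde G$ & $93284$ & $-6587$ & $128$ & $-1$ & &\\
 & $\tilde D$ & $-29643$ & $70558$ & $-848$ & $17$ & &\\
 & $\tilde l$ & $49985$ & $-11993$ & $350$ & $-5$ & &\\
\midrule
5 & $\tau$ & $49100$ & $-74500$ & $-4910$ & $490$ & $150$ &\\
 & $\tilde G$ & $94915$ & $-5004$ & $81$ & $-1$ & &\\
 & $\tilde D$ & $-29091$ & $71052$ & $-530$ & $9$ & &\\
 & $\tilde l$ & $46364$ & $-9080$ & $220$ & $-3$ & &\\
\bottomrule
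\end{tabular}
\end{table}

\subsection{Low frequencies}

\begin{lemma}[Low frequencies]\label{lem:low}
For $X\leq1.44$ we have $G>0$ and $\Phi(\eta,\sigma_n(\eta))>0$.
\end{lemma}

\begin{proof}
Expand the sines and cosines in \eqref{eq:pmq}, and use
\[
\Av\zeta^{2j}=\frac{1\cdot3\cdots(2j-1)}{d(d+2)\cdots(d+2j-2)}\,X^j .
\]
This gives power series for $G,D,l$ with rational coefficients. For example,
when $n=2$ they begin, with rounded coefficients,
\begin{align*}
G&=1-0.2370370X+0.0210700X^2-0.0008919X^3+0.0000220X^4-0.0000004X^5+\cdots,\\
D&=-1.0341333+1.1443894X-0.1582521X^2+0.0117393X^3-0.0004497X^4+0.0000104X^5-\cdots,\\
l&=0.88-0.4693333X+0.0609022X^2-0.0033841X^3+0.0001034X^4-0.0000020X^5+\cdots.
\end{align*}
For each $n$ and each $j\geq7$, the term of degree $j$ is at most
$j\,\theta^{2j}/(2j)!$ in modulus. So these terms contribute less than $10^{-7}$.
Rewriting the terms of degree at most six in the Chebyshev basis, and using
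$|T_j|\leq1$, we find
\begin{equation}\label{eq:approx}
|G-\tilde G|,\ |D-\tilde D|,\ |l-\tilde l|\leq4\cdot10^{-5}.
\end{equation}
In particular, $G>0$ and $l>0$.

Next expand
$\tilde G(\tau^2+\tilde D)-(\tau-\tilde l)^2=\sum_j\gamma_jT_j$ by the rule
$2T_iT_j=T_{i+j}+T_{|i-j|}$. The coefficients, in units of $10^{-6}$ and to
within one unit, are
\[
\begin{array}{c|rrrrrrrr|c}
n&\gamma_0&\gamma_1&\gamma_2&\gamma_3&\gamma_4&\gamma_5&\gamma_6&\gamma_7&
\sum_{j\geq8}|\gamma_j|\\ \hline
2&499&1&3&-4&16&-39&62&56&<2\\
3&957&56&-36&-21&73&-9&80&17&<2\\
4&627&70&0&27&9&-76&60&1&<2\\
5&903&38&-15&-21&18&-14&40&1&<2
\end{array}
\]
In each row $\gamma_0-\sum_{j\geq1}|\gamma_j|>3\cdot10^{-4}$. Summing moduli of
coefficients also gives $|\tau^2+\tilde D|\leq0.6$ and $|\tau-\tilde l|\leq0.8$.
Since $0<G\leq1$, it follows from \eqref{eq:approx} that
\[
\Phi(\eta,\tau)\geq3\cdot10^{-4}-4\cdot10^{-5}\,(0.6+1+1.7)>0 .
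\]
The assertion now follows from \eqref{eq:truncate}.
\end{proof}

\subsection{High frequencies}

\begin{lemma}[High frequencies]\label{lem:high}
For $X\geq1.44$ we have $G>0$ and $GD\geq l^2$.
\end{lemma}

\begin{proof}
\emph{Step 1: the plane.} For $n=2$, integration by parts in \eqref{eq:pmq} gives
the exact formulas
\begin{align*}
G&=\frac15+\frac45\,\frac{\sin\theta}\theta,\\
l&=\frac4{75}+0.36\cos\theta+\int_0^1(0.36+0.32s-0.16s^2)\cos(\theta s)\dd s,\\
D&=0.1845\,\theta^2+0.162\,\theta\sin\theta-0.468\cos\theta-\frac{692}{1875}
+\int_0^1\psi(s)\cos(\theta s)\dd s,
\end{align*}
where $\psi(s)=0.252-1.152s+0.304s^2+0.128s^3-0.032s^4$. On $[0,1]$ we have
$|\psi|\leq\frac12$.

For $\theta\geq6.4$ these formulas give
\[
G\geq0.075,\qquad D\geq0.1845\,\theta^2-0.162\,\theta-1.34>5.1,\qquad
|l|\leq0.52+\frac{0.36}\theta<0.58,
\]
and the assertion follows.

On $[1.6,6.4]$, the second derivatives with respect to $\theta$ satisfy
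$|G''|\leq\frac4{15}$, $|l''|\leq0.53$ and $|D''|\leq2.5$. On a grid of mesh
$0.4$, the functions $G,l,D$ therefore differ from their piecewise linear
interpolants by at most $0.006$, $0.011$ and $0.05$, respectively. At the grid
points the formulas give
\[
\begin{array}{c|ccccccc}
\theta&1.6&2.0&2.4&2.8&3.2&3.6&4.0\\ \hline
G\geq&0.699&0.563&0.425&0.295&0.185&0.101&0.048\\
D\geq&0.31&0.86&1.36&1.78&2.11&2.36&2.59\\
|l|\leq&0.321&0.097&0.106&0.260&0.348&0.362&0.305
\end{array}
\]
\[
\begin{array}{c|cccccc}
\theta&4.4&4.8&5.2&5.6&6.0&6.4\\ \hline
G\geq&0.026&0.033&0.064&0.109&0.162&0.214\\
D\geq&2.85&3.22&3.78&4.57&5.60&6.85\\
|l|\leq&0.190&0.040&0.120&0.263&0.366&0.413
\end{array}
\]
In every column $(G-0.006)(D-0.05)\geq(|l|+0.011)^2$, with both factors positive.
The set $\{(x_1,x_2,x_3):x_1,x_2>0,\ x_1x_2\geq x_3^2\}$ is convex. Hence the same
inequality holds for the interpolants, which proves the assertion.

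\smallskip\noindent
\emph{Step 2: bounds for $n=3,4,5$.} Let $C(\theta)=\Av\cos(\theta e_1)$. This is
$J_0(\theta)$, $\sin\theta/\theta$ or $2J_1(\theta)/\theta$, respectively. We use
two standard facts \cite[Chapters~9 and~11]{AS}. First,
$-0.41\leq C(\theta)\leq0.72$ for $\theta\geq1.6$. Second,
$\int_0^\theta J_0\geq0.66$ for $\theta\geq1$; the minimum $0.6688\ldots$ occurs
at the second zero of $J_0$.

Since $\mu=2$, we have $G=\theta^{-1}\int_0^\theta C$. Writing
$(e_1,e_2)=r(\cos\varphi,\sin\varphi)$ shows that $G$ is an average of the
numbers $(r\theta)^{-1}\int_0^{r\theta}J_0$ with $0<r\leq1$. Each of these is at
least $0.66/\theta$; when $r\theta\leq1$, use $J_0\geq\frac34$. Also
$C(\theta)\geq1-\theta^2/4$. Thus
\begin{equation}\label{eq:G}
G\geq\max\bigl\{1-0.149X,\ 0.495X^{-1/2}\bigr\}.
\end{equation}

We next bound $p$. One has $\rho^2\leq a^2h^2(\zeta^4+n^{-2})$. For
$|h\zeta|\leq1$ this holds because $\rho$ is a difference of two nonnegative
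terms, and for $|h\zeta|\geq1$ it follows from Cauchy--Schwarz. Hence
$p\leq0.064X^2+0.02$.

One also has $\rho^2\leq\frac{10}9a^2\zeta^2\sin^2(h\zeta)+10\alpha^2$. The
function $\phi^2-\frac14$ is convex and decreasing on $[0,1]$ and vanishes at
$1$, so its cosine transform is nonnegative. As $\sin x/x\geq-\frac14$, this
yields $\int_0^1\phi^2\sin^2(h\zeta)\dd s\leq\frac13$. Hence $p\leq0.54X+0.2$, and
altogether
\begin{equation}\label{eq:D}
D\geq\max\bigl\{X-1.02-0.064X^2,\ 0.46X-1.2\bigr\}.
\end{equation}

Finally, integration by parts gives
\begin{equation}\label{eq:l}
l=\beta-0.9+0.45\,(C+G)+\frac{0.8}n\int_0^1s\phi(s)\bigl(1+C(\theta s)\bigr)\dd s .
\end{equation}
The last term lies in $[0,\frac8{15n}]$, and $0<G\leq1$. Therefore $|l|\leq0.64$.

\smallskip\noindent
\emph{Step 3: conclusion for $n=3,4,5$.} We claim that $GD\geq0.45$ for
$X\geq1.9$. On $[1.9,5]$, the product of the first bounds in \eqref{eq:G} and
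\eqref{eq:D} is log-concave and exceeds $0.45$ at both endpoints. On $[5,9]$, the
function $0.495X^{-1/2}(X-1.02-0.064X^2)$ is concave and exceeds $0.45$ at both
endpoints. On $[9,\infty)$, the function $0.495X^{-1/2}(0.46X-1.2)$ is increasing
and exceeds $0.45$ at $X=9$. This proves the claim, and $0.45>0.64^2$.

On $[1.44,1.9]$, the same bounds give $GD\geq0.2$. Inserting
$1-x^2/2\leq\cos x\leq1-x^2/2+x^4/24$ in \eqref{eq:l} gives $0<l<0.4$ on this
interval. This completes the proof.
\end{proof}

\subsection{The integrals of the symbols}

\begin{proposition}[Explicit symbols]\label{prop:symbols}
The symbols \eqref{eq:sigma} are admissible, and
\[
K(\sigma_2)<1.0526,\qquad K(\sigma_3)<1.112,\qquad
K(\sigma_4)<1.156,\qquad K(\sigma_5)<1.188 .
\]
\end{proposition}

\begin{proof}
Admissibility follows from Lemmas~\ref{lem:low} and~\ref{lem:high} and
Proposition~\ref{prop:criterion}. Since $|T_j'|\leq j^2$, each $\tau$ is strictly
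decreasing on $[-1,1]$. Let $z_0$ be its zero and put $r_0^2=0.72(1+z_0)$. Then
\[
K(\sigma_n)=\frac{2d\,\omega_d}{\omega_n}
\int_0^{r_0}\tau\Bigl(\frac{r^2}{0.72}-1\Bigr)r^{d-1}\dd r .
\]
The integrand is a polynomial. The values, to within one unit in the last digit,
are
\[
\begin{array}{c|cccc}
n&2&3&4&5\\ \hline
z_0&0.7724&0.7292&0.6978&0.6601\\
\text{integral}&0.82663&0.3704&0.2268&0.1583\\
2d\,\omega_d/\omega_n&4/\pi&3&16/\pi&15/2\\
K(\sigma_n)&1.05250&1.1113&1.1551&1.1876
\end{array}
\]
and the stated bounds follow.
\end{proof}

\section{A Universal Eigenvalue Constant}\label{sec:constant}

Define
\[
C_n^{\mathrm{sw}}=\sup\bigl\{K(\sigma)^{-2/n}:\sigma\text{ is admissible}\bigr\}.
\]

\begin{theorem}[Individual bound]\label{thm:main}
Let $\Omega\subset\R^n$, $n\geq2$, be open, with $0<V=|\Omega|<\infty$. Then, for
all $k\geq1$,
\[
\lambda_k(\Omega)\geq C_n^{\mathrm{sw}}\,C_nV^{-2/n}k^{2/n}.
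\]
Moreover, $C_2^{\mathrm{sw}}>0.95$, and $C_n^{\mathrm{sw}}>0.93$ for every
$n\geq3$.
\end{theorem}

\begin{proof}
The eigenvalue bound is Proposition~\ref{prop:sweep}. For $2\leq n\leq5$,
Proposition~\ref{prop:symbols} gives the last column of
Table~\ref{tab:constants}, with strict inequalities.

For $n\geq6$ we use $C_n^{\mathrm{sw}}\geq b_n$. Formula \eqref{eq:bn} gives
$b_6>0.935$ and $b_7>0.941$. Log-convexity of the Gamma function gives
$\omega_{n-1}/\omega_n\leq\sqrt{(n+1)/(2\pi)}$. Hence, for all $n\geq2$,
\begin{equation}\label{eq:bn-bound}
b_n^{-n/2}\leq\sqrt{\frac2\pi}\Bigl(1+\frac1n\Bigr)^{n/2}
<\sqrt{\frac{2e}\pi}<1.316 .
\end{equation}
In particular, $b_n>0.933$ for $n\geq8$.
\end{proof}

\begin{proposition}[Strict comparison and the limit of the method]\label{prop:chain}
The inequalities \eqref{eq:chain} hold for every $n\geq2$.
\end{proposition}

\begin{proof}
The bound $b_n>(\pi/(2e))^{1/n}$ is contained in \eqref{eq:bn-bound}.

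\smallskip\noindent
\emph{Step 1: $C_n^{\mathrm{WX}}<b_n$.} Put $r=n/2$. The proof of
\cite[Proposition~4.2]{WX2} shows that $C_n^{\mathrm{WX}}\leq2^{1/r}/t_*$, where
$t_*>1$ solves
\[
t_*^r=2r\int_0^{t_*}\frac{t^{r-1}}{1+t}\dd t .
\]
Give $t$ the probability density $rt^{r-1}t_*^{-r}$ on $(0,t_*)$. Its mean is
$\bar t=rt_*/(r+1)$, its variance is $\bar t^{\,2}/(r(r+2))$, and
$\mathbb E(1+t)^{-1}=\frac12$. Taking expectations in
$\frac4{1+t}=3-t+\frac{(1-t)^2}{1+t}$ shows that $\bar t\geq1$ and
\[
\bar t-1\geq\frac{\operatorname{Var}t}{1+t_*}\geq\frac1{(r+2)(2r+1)} .
\]
It follows that
\[
C_n^{\mathrm{WX}}\leq u_n:=2^{2/n}\,\frac{n(n+1)(n+4)}{(n+2)^2(n+3)} .
\]
For $2\leq n\leq10$, direct evaluation gives $b_n-u_n>0.006$. For $n\geq11$,
\[
u_n^{-n/2}\geq\frac12\exp\Bigl(1-\frac1n+\frac n{(n+2)(n+3)}\Bigr)>1.317,
\]
and \eqref{eq:bn-bound} applies.

\smallskip\noindent
\emph{Step 2: $b_n<C_n^{\mathrm{sw}}$.} Take $\beta$ and $\tau_0$ from
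\eqref{eq:parabola}. Let $\nu$ be $\varepsilon$ times the average over $e$, with
$a=1$, $\alpha=0$ and a small fixed $h>0$. Then $p\leq\varepsilon X$,
$|m|\leq\varepsilon\sqrt X$ and $q\leq\varepsilon$. So, for small $\varepsilon$,
we have $G>0$ everywhere and $GD\geq l^2$ for $X\geq4$.

For $X\leq4$ we have $l>0$, and the equation $\Phi(\eta,\tau)=0$ has a root
\[
\tau_\varepsilon=\tau_0+\frac\varepsilon\beta
\Bigl(\frac{hX}d(\tau_0-\beta)+O(h^2)\Bigr)+O(\varepsilon^2),
\]
uniformly in $\eta$. By \eqref{eq:truncate} and
Proposition~\ref{prop:criterion}, the symbol
$(\tau_\varepsilon)_+\one_{\{X\leq4\}}$ is admissible.

On the ball $\{\tau_0>0\}$, the function $\tau_0-\beta$ has mean zero and is
strictly decreasing in $X$. Hence $X(\tau_0-\beta)$ has negative integral over
this ball. Choosing first $h$ and then $\varepsilon$ small, we obtain an
admissible symbol whose integral is less than that of $(\tau_0)_+$.

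\smallskip\noindent
\emph{Step 3: $C_n^{\mathrm{sw}}<1$.} Taking $O=\R^d$ in \eqref{eq:admissible}
shows that every admissible symbol satisfies $\sigma\geq\sigma_*$ almost
everywhere. Suppose that $C_n^{\mathrm{sw}}=1$. Then some sequence of admissible
symbols converges to $\sigma_*$ in $L^1$. Hence $\sigma_*$ satisfies
\eqref{eq:admissible} for every bounded $O$ and, by density, for all
$v\in H_0^1(O)$.

Let $w$ be $2\pi$-periodic, equal to $\cos(2y_1/3)$ for $|y_1|<3\pi/4$, and zero
on the rest of $[-\pi,\pi]$. Its mean is $3/(2\pi)$. Put
$v=w(y_1)\chi(\varepsilon y)$ with $0\neq\chi\in C_c^\infty(\R^d)$, and let
$O=\{v\neq0\}$. The symbol $\sigma_*$ is continuous, equals one at the origin,
and vanishes at all nonzero integer points. Therefore
\[
S_{\sigma_*}v=\frac3{2\pi}\chi(\varepsilon y)+o(\varepsilon^{-d/2})
\qquad\text{in }L^2(\R^d).
\]
Letting $\varepsilon\to0$ in \eqref{eq:admissible} gives
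$\frac{3\pi}2\bigl(\frac3{2\pi}\bigr)^2\geq\frac59\cdot\frac{3\pi}4$. This says
that $\pi^2\leq8.1$, which is false.
\end{proof}

\section{Conclusion and Outlook}

By Theorem~\ref{thm:main}, every Dirichlet eigenvalue of an open set of finite
measure exceeds $93\%$ of P\'olya's conjectured bound. In the plane it exceeds
$95\%$ of that bound. The sweeping estimate reduces the problem to a single
inequality on sections, and Lemma~\ref{lem:two-point} controls what the
multiplier carries out of a section, whatever its shape.

P\'olya's conjecture for general open sets is not settled here. Other measures
$\nu$, or inequalities involving more than two points, may improve the constants.
However, Proposition~\ref{prop:chain} shows that no choice of admissible symbols
yields the coefficient one. The obstruction comes from sections with gaps on the
scale of the wavelength. A proof of the conjecture along these lines would have
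to use more than \eqref{eq:admissible}, for instance an evolution adapted to the
individual sections or information from several sweeping directions.

\begin{thebibliography}{99}

\bibitem{AS} M.~Abramowitz and I.~A.~Stegun (eds.), \emph{Handbook of
Mathematical Functions}, National Bureau of Standards, 1964.

\bibitem{Berezin} F.~A.~Berezin, Covariant and contravariant symbols of
operators, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{36} (1972), 1134--1167.

\bibitem{CHSH} J.~F.~Clauser, M.~A.~Horne, A.~Shimony and R.~A.~Holt, Proposed
experiment to test local hidden-variable theories, \emph{Phys. Rev. Lett.}
\textbf{23} (1969), 880--884.

\bibitem{FLPS} N.~Filonov, M.~Levitin, I.~Polterovich and D.~A.~Sher, P\'olya's
conjecture for Euclidean balls, \emph{Invent. Math.} \textbf{234} (2023),
129--169.

\bibitem{GK} I.~C.~Gohberg and M.~G.~Krein, \emph{Theory and Applications of
Volterra Operators in Hilbert Space}, American Mathematical Society, 1970.

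\bibitem{Laptev} A.~Laptev, Dirichlet and Neumann eigenvalue problems on domains
in Euclidean spaces, \emph{J. Funct. Anal.} \textbf{151} (1997), 531--545.

\bibitem{LiYau} P.~Li and S.-T.~Yau, On the Schr\"odinger equation and the
eigenvalue problem, \emph{Comm. Math. Phys.} \textbf{88} (1983), 309--318.

\bibitem{Polya} G.~P\'olya, On the eigenvalues of vibrating membranes,
\emph{Proc. London Math. Soc.} (3) \textbf{11} (1961), 419--433.

\bibitem{SBU} H.~Schulz-Baldes and L.~Urban, Space versus energy oscillations of
Pr\"ufer phases for matrix Sturm--Liouville and Jacobi operators,
arXiv:1907.11494.

\bibitem{Speciel} R.~Speciel, Planar Dirichlet eigenvalue bounds from a trace
identity, arXiv:2610.05636.

\bibitem{TW} Q.~Tang and Z.~Wang, Strict Dirichlet P\'olya inequality for simply
connected planar domains, arXiv:2610.13139.

\bibitem{WX1} Y.~Wang and H.~Xie, Improved leading coefficient in the individual
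Berezin--Li--Yau bound via energy orthogonality, arXiv:2609.23923.

\bibitem{WX2} Y.~Wang and H.~Xie, Improved Berezin--Li--Yau bounds for Dirichlet
eigenvalues via Fourier coupling and frequency concentration, arXiv:2611.01741.

\end{thebibliography}

\end{document}
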